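\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\title[The charge gap of the quantum Hall ferromagnet]{The exact charge gap of the Coulomb quantum Hall ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider spin-$\frac12$ electrons with Coulomb repulsion in the lowest Landau level. We prove that at filling factor one and zero Zeeman energy the many-body charge gap converges, in the thermodynamic limit, to $\frac12\sqrt{\pi/2}\,e^2/(\epsilon\ell_B)$. This is the value predicted in 1993 by Sondhi, Karlhede, Kivelson and Rezayi \cite{SKKR} from a skyrmion trial state. The main step is a coercive estimate with the sharp constant, valid for all many-body states. It comes from writing the projected Coulomb interaction in terms of integer valued local charges, and it is a many-body counterpart of the topological coercivity of Stubbs and Zworski \cite{SZ}. We also show that a small Zeeman splitting $g$ raises the energy per charge of a dilute system of pairs of charges by an amount of order exactly $g^{1/3}$, and that each charge then reverses of order $g^{-2/3}$ spins.
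\end{abstract}

\maketitle

\section{Introduction}
\label{s:intr}

This note determines the charge gap of the two-dimensional electron gas in a strong magnetic field at filling factor one. The electrons have spin $\frac12$ and are confined to the lowest Landau level, so they fill half of a flat band of multiplicity two. Without a Zeeman term there is no one-particle gap, and any gap has to come from the Coulomb repulsion.

We measure lengths in units of the magnetic length $\ell_B$ and energies in units of $e^2/(\epsilon\ell_B)$. The electrons live on a square torus $\mathbb R^2/\Lambda$ with $M$ flux quanta and a uniform neutralising background. The projected $N$-electron Hamiltonian is
\begin{equation}
\label{eq:H}
 H=\frac1M\sum_{q\in\Lambda^*\setminus0}w(q)\sum_{i<j}T^{(i)}_qT^{(j)}_{-q}-gS^3,
 \qquad w(q):=\frac{e^{-|q|^2/2}}{|q|}.
\end{equation}
Here $T_q$ are the magnetic translations recalled in \S\ref{s:rev}, $S^3=\frac12(N_\up-N_\dn)$, and $g\in[0,1]$ is the Zeeman splitting. We write $E(N)$ for the lowest eigenvalue of \eqref{eq:H}, with no restriction on the spin.

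For $N=M$ the filled spin-up level is a ground state. Removing one electron from it and adding another far away costs
\[
 \Delta_0:=\sqrt{\pi/2}
\]
when $g=0$; see \cite{BIE,KH}. Sondhi, Karlhede, Kivelson and Rezayi \cite{SKKR} found that large spin textures, the skyrmions, carry the same charges at half the price. They predicted that $\frac12\Delta_0$ is the true gap. A trial state only bounds the gap from above, and the problem is to show that no other state, however correlated, does better. We prove that at $g=0$
\begin{equation}
\label{eq:gap}
 \lim_{M\to\infty}\big(E(M+1)+E(M-1)-2E(M)\big)=\tfrac12\sqrt{\pi/2}.
\end{equation}

The lower bound is Theorem~\ref{t:2}. It holds for every excess charge $Q$:
\begin{equation}
\label{eq:main}
 E(M+Q)-E(M)+\tfrac12\Delta_0Q\ \geq\ |Q|\Big(\tfrac14\Delta_0+cg^{1/3}-C\sqrt{|Q|/M}\Big),
\end{equation}
with absolute constants $c,C>0$. Theorem~\ref{t:3} shows that $\frac14\Delta_0$ is optimal whenever $|Q|/M\to0$, including the case in which $M\to\infty$ first at a fixed density. Thus at $g=0$ the chemical potential jumps from $-\frac34\Delta_0$ to $-\frac14\Delta_0$. The same theorem shows that the power $g^{1/3}$ is optimal for even $Q$, and that the number of reversed spins per charge diverges as $g\to0$.

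The strategy has a parallel in the work of Stubbs and Zworski \cite{SZ} on twisted bilayer graphene. They write the energy above a polarised flat band state as a sum of squares, and show that a mismatch of Chern numbers keeps the squares from vanishing simultaneously. That gives coercivity of the Hartree--Fock Hessian, with a constant obtained by compactness. In our problem the mismatch is $Q$: for a slowly varying texture it is, up to sign, the Chern number of the line bundle of spin directions \cite{LK,SKKR}. To reach all many-body states, and the sharp constant, we choose the squares so that each one is a local version of that integer. Let $Q_J(z)$ be the excess charge in the $J$ orbitals closest to the point $z$. Up to finite size corrections, Theorem~\ref{t:1} expresses the Coulomb energy above the ferromagnet as
\begin{equation}
\label{eq:idea}
 \sum_{J\geq1}\int\big(\alpha_JQ_J(z)^2+\beta_JQ_J(z)Q_{J+1}(z)\big)\frac{dz}{2\pi},
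 \qquad \alpha_J,\beta_J>0.
\end{equation}
For fixed $z$ the $Q_J(z)$ commute and take integer values, and consecutive ones differ by at most one. Hence $Q_J^2\geq|Q_J|$ and $Q_JQ_{J+1}\geq0$. The integral of $Q_J$ is $JQ$, and the orthogonality of Laguerre polynomials gives $\sum J\alpha_J=\frac14\Delta_0$.

Some comments on earlier work are in order. The classical counterpart of \eqref{eq:main} is the Belavin--Polyakov bound \cite{BP} for the sigma model, on which the prediction of \cite{SKKR} rests. For a contact interaction, skyrmions are exact zero modes and the gap is explicit; see MacDonald, Fertig and Brey \cite{MFB}. For the Coulomb interaction the evidence has come from Hartree--Fock theory \cite{FBCM}, exact diagonalisation \cite{Re,WQ} and experiment \cite{Ba}. We know of no earlier proof even of the positivity of the limit \eqref{eq:gap}. Rigorous gaps at fractional filling concern spinless pseudopotential models \cite{NWY,LNWY,OA}. For the flat bands of twisted bilayer graphene, Becker, Lin and Stubbs \cite{BLS} study the cost of adding or removing an electron, and Stubbs, Ragone, MacDonald and Lin \cite{SRML} determine the ground states and raise the question of gaps in the presence of skyrmions. The decomposition of the unprojected Coulomb potential into balls is due to Fefferman and de la Llave \cite{FdL}; see also \cite{HS}. After the projection the squares $Q_J^2$ alone cannot reproduce the interaction, and the new point in \eqref{eq:idea} is that the products $Q_JQ_{J+1}$ repair this with positive coefficients. Our trial states have the form introduced in \cite{FBCM}, with profiles known from noncommutative solitons \cite{Pa,LLY}. The advantage of doubly charged skyrmions at small $g$ was pointed out in \cite{LLKS,NK}.

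\section{Review of the lowest Landau level}
\label{s:rev}

We collect standard facts in the form needed later. Inner products are antilinear in the first entry, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms. The constants $c,C>0$ never depend on $M$, $Q$ or $g$.

The lowest Landau level in the plane is identified with $L^2(\mathbb R)$. The compression to it of the plane wave with wave vector $q$ is $e^{-|q|^2/4}W_q$, where $W_q=\exp(iq_1x+q_2\partial_x)$, that is,
\begin{equation}
\label{eq:W}
 (W_qf)(x)=e^{iq_1(x+q_2/2)}f(x+q_2),\qquad W_qW_p=e^{-\frac i2q\wedge p}W_{q+p},
\end{equation}
with $q\wedge p=q_1p_2-q_2p_1$. For a trace class operator $B$ we have the Plancherel formula
\begin{equation}
\label{eq:Plan}
 \int_{\mathbb R^2}|\tr W_qB|^2\,dq=2\pi\|B\|_2^2.
\end{equation}
Let $\varphi_j$, $j\geq0$, be the Hermite functions and $a=(x+\partial_x)/\sqrt2$, so that $a\varphi_j=\sqrt j\,\varphi_{j-1}$. Throughout, $u:=|q|^2/2$. With $L_j$ the Laguerre polynomials,
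\begin{equation}
\label{eq:Fj}
 F_j(q):=\langle\varphi_j,W_q\varphi_j\rangle=e^{-u/2}L_j(u),\qquad
 |\langle\varphi_j,W_q\varphi_k\rangle|\leq5^{(j+k)/2}e^{-u/4}.
\end{equation}
For the bound, write $W_q=e^{-u/2}e^{\zeta a^*}e^{-\bar\zeta a}$ with $|\zeta|^2=u$, and note that
$\|e^{\pm\bar\zeta a}\varphi_k\|^2=\sum_i\binom kiu^i/i!\leq5^ke^{u/4}$.

For the torus put
\[
 b:=\sqrt{2\pi M},\qquad h:=2\pi/b=b/M,\qquad\Lambda:=b\mathbb Z^2\subset\Lambda^*:=h\mathbb Z^2.
\]
The lowest Landau level is now the $M$-dimensional space $\mathfrak h$ of $b$-periodic functions on $h\mathbb Z$, with $\|f\|^2=h\sum_{x\in h\mathbb Z/b\mathbb Z}|f(x)|^2$. For $q\in\Lambda^*$ the formula in \eqref{eq:W} defines a unitary operator $T_q$ on $\mathfrak h$, and the compressed plane wave is $e^{-|q|^2/4}T_q$. Since $1/|x|$ has Fourier transform $2\pi/|q|$, this leads to \eqref{eq:H}; see \cite{YHL,Ha}. (A Madelung term would add $N$ times a constant of size $\cO(M^{-1/2})$ and would change none of our statements.)

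For $p\in\Lambda$ the operator $T_p$ is the scalar $\epsilon_p:=e^{ip_1p_2/2}=\pm1$, while $\tr T_q=0$ for $q\notin\Lambda$. Hence the $M^{-1/2}T_q$, with $q$ running through representatives of $\Lambda^*/\Lambda$, form an orthonormal basis of the operators on $\mathfrak h$. Moreover,
\begin{equation}
\label{eq:twirl}
 M^{-2}\sum_{\xi\in\Lambda^*/\Lambda}T_\xi BT_\xi^*=M^{-1}(\tr B)\,I.
\end{equation}

The plane and the torus are related by the periodisation
\[
 (\cZ f)(x):=\sum_{n\in\mathbb Z}f(x+nb),\qquad x\in h\mathbb Z,
\]
defined for Schwartz functions. It satisfies $\cZ W_q=T_q\cZ$ for $q\in\Lambda^*$, and
\begin{equation}
\label{eq:Zak}
 \langle\cZ f,\cZ f'\rangle=\sum_{p\in\Lambda}\epsilon_p\langle f,W_pf'\rangle,\qquad
 |\cZ f\rangle\langle\cZ f|=\frac1M\sum_{q\in\Lambda^*}\langle W_qf,f\rangle T_q.
\end{equation}
The first identity is the Poisson summation formula. The second follows from the first by pairing both sides with each $T_q$.

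We will also use the polynomials
\[
 P_0:=0,\qquad P_J:=L_0+\dots+L_{J-1}=L^{(1)}_{J-1},\qquad P_J(0)=J.
\]
For $J,J'\geq1$ they satisfy \cite[\S5.1]{Sz}
\begin{gather}
\label{eq:rec}
 J(P_{J+1}+P_{J-1})=(2J-u)P_J,\qquad uP_J'=(J-1)P_J-JP_{J-1},\\
\label{eq:orth}
 \int_0^\infty P_JP_{J'}\,ue^{-u}du=J\delta_{JJ'},\qquad\int_0^\infty L_j^2\,e^{-u}du=1.
\end{gather}
Finally, we need an averaged bound on the $F_j$ at the points of $\Lambda$. The Hille--Hardy formula \cite[\S5.1]{Sz} reads
\[
 \sum_{j\geq0}r^jF_j(q)^2=\frac1{1-r}\exp\Big(-u\,\frac{1+r}{1-r}\Big)I_0\Big(\frac{2u\sqrt r}{1-r}\Big),\qquad 0<r<1.
\]
Take $r=1-1/J$ with $J\geq2$, and use $I_0(t)\leq Ce^t/\sqrt t$. This gives
$\sum_{j\leq2J}F_j(q)^2\leq CJ^{1/2}|q|^{-1}e^{-|q|^2/(8J)}$. Comparison with an integral bounds the sum of the right hand side over $\Lambda\setminus0$ by $CJ/M$. Since $F_j(0)=1$,
\begin{equation}
\label{eq:sample}
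 \sum_{j\leq2J}\sum_{p\in\Lambda}F_j(p)^2\leq CJ.
\end{equation}

\section{The Coulomb interaction projected to the flat band}
\label{s:flat}

\subsection{The energy as a sum of squares}
We work on the fermionic Fock space over $\mathfrak h\otimes\mathbb C^2$. Let $\rho_q$ be the second quantisation of $T_q\otimes I$, and put
\begin{equation}
\label{eq:cH}
 \tilde\rho_q:=\rho_q-\tr_{\mathfrak h}T_q,\qquad
 \cH:=\frac1{2M}\sum_{q\in\Lambda^*\setminus0}w(q)\,\tilde\rho_q^*\tilde\rho_q,\qquad
 K:=M-N_\up+N_\dn.
\end{equation}
Thus $\tilde\rho_q^*=\tilde\rho_{-q}$, and $\tilde\rho_0=N-M=:Q$ is the excess charge. The operator $K=M-2S^3$ counts spin-up holes and spin-down electrons. Both $\cH$ and $K$ are nonnegative and annihilate the filled spin-up level.

The first term in \eqref{eq:H} equals
\begin{equation}
\label{eq:V}
 V:=\frac1{2M}\sum_{q\neq0}w(q)\rho_q^*\rho_q-\tfrac12\Delta_MN,\qquad
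 \Delta_M:=\frac1M\sum_{q\neq0}w(q)=\Delta_0+\cO(M^{-1/2}).
\end{equation}
Here $\Delta_M$ is a midpoint Riemann sum for $(2\pi)^{-1}\int w=\Delta_0$. The operators $\rho_q$ and $\tilde\rho_q$ differ only for $q\in\Lambda$, and $\sum_{\Lambda\setminus0}w=\cO(e^{-\pi M})$. Therefore, in operator norm,
\[
 H=\cH+\tfrac12gK-\tfrac12\Delta_MN-\tfrac12gM+\cO(e^{-M}).
\]
Let $e(Q)=e(Q,g)$ be the lowest eigenvalue of $\cH+\frac12gK$ on the states with $N=M+Q$, $|Q|\leq M$. Since $e(0)=0$,
\begin{equation}
\label{eq:Ee}
 E(M+Q)-E(M)+\tfrac12\Delta_0Q=e(Q)+\cO(|Q|M^{-1/2}).
\end{equation}
So it suffices to study $e(Q)$.

\begin{lem}
\label{l:lip}
We have $e(-Q)=e(Q)$ and $|e(Q)-e(Q')|\leq C|Q-Q'|$.
\end{lem}

\begin{proof}
Fix an orthonormal basis of $\mathfrak h$, with annihilation operators $c_{m,\sigma}$. The antiunitary particle--hole transformation $c_{m,\sigma}\mapsto c^*_{m,-\sigma}$ sends $\tilde\rho_q$ to $-\tilde\rho_{-q}$ and preserves $K$. This gives the symmetry.

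If $\Psi$ is a normalised $N$-electron ground state, consider the $(N-1)$-electron mixed state $N^{-1}\sum c_{m,\sigma}|\Psi\rangle\langle\Psi|c^*_{m,\sigma}$. The expectations of $V$ and $S^3$ in it are those in $\Psi$, multiplied by $1-2/N$ and $1-1/N$ respectively. As $V\geq-\frac12\Delta_MN$ by \eqref{eq:V}, we obtain $E(N-1)\leq E(N)+\Delta_M+\frac12g$. Hence $e(Q-1)\leq e(Q)+C$, and the symmetry gives $e(Q+1)\leq e(Q)+C$.
\end{proof}

\subsection{Decomposition into discs}
The function $e^{-u/2}P_J(u)$ is the form factor of the projection onto the first $J$ orbitals, which plays the role of a disc of area $2\pi J$. Since $\frac12w(q)=e^{-u}(8u)^{-1/2}$, the next result decomposes the Coulomb interaction into such discs.

\begin{thm}
\label{t:1}
There are numbers $\alpha_J,\beta_J$, $J\geq1$, lying between $cJ^{-5/2}$ and $CJ^{-5/2}$, such that for every $u>0$
\begin{equation}
\label{eq:dec}
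 \frac1{\sqrt{8u}}=\sum_{J\geq1}\big(\alpha_JP_J(u)^2+\beta_JP_J(u)P_{J+1}(u)\big).
\end{equation}
They satisfy
\begin{equation}
\label{eq:sumrule}
 \sum_{J\geq1}J\alpha_J=\tfrac14\Delta_0.
\end{equation}
\end{thm}

\begin{proof}
We look for a series annihilated by $\mathcal D:=u\partial_u+\frac12$. Multiply the first relation in \eqref{eq:rec} by $P_{J+1}$, multiply the same relation with index $J+1$ by $P_J$, and subtract. With $S_J:=J(P_J^2-P_{J-1}P_{J+1})$, the result is $S_{J+1}-S_J=(P_{J+1}-P_J)^2$. Hence
\begin{equation}
\label{eq:Turan}
 S_J=\sum_{j=0}^{J-1}(P_{j+1}-P_j)^2=\sum_{j=0}^{J-1}L_j^2.
\end{equation}
The second relation in \eqref{eq:rec} gives
\begin{equation}
\label{eq:DP}
\begin{split}
 \mathcal D(P_J^2)&=(2J-\tfrac32)P_J^2-2JP_{J-1}P_J,\\
 \mathcal D(P_JP_{J+1})&=(2J-\tfrac12)P_JP_{J+1}-(2J+1)P_J^2+S_J.
\end{split}
\end{equation}
Suppose that $\beta_J=B_{J-1}-B_J$ for some sequence $B_J$, $J\geq0$, and that for all $J\geq1$
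\begin{equation}
\label{eq:system}
 (4J-3)\alpha_J=4J\beta_J-4B_J,\qquad(4J-1)\beta_J=4(J+1)\alpha_{J+1}+4B_J.
\end{equation}
Let $G_n$ be the $n$th partial sum in \eqref{eq:dec}. By \eqref{eq:Turan},
\[
 \sum_{J=1}^n\beta_JS_J=\sum_{j=0}^{n-1}B_j(P_{j+1}-P_j)^2-B_nS_n.
\]
We insert this in $\mathcal DG_n$, computed from \eqref{eq:DP}, and expand the squares. For $J<n$ the coefficients of $P_J^2$ and of $P_JP_{J+1}$ vanish by \eqref{eq:system}. What remains is
\begin{equation}
\label{eq:bdry}
 \mathcal DG_n=(2n-\tfrac12)\beta_nP_nP_{n+1}-B_nP_n^2-B_nS_n.
\end{equation}

We next construct a positive solution of \eqref{eq:system}. For $J\geq2$ put
\[
 f_J(x):=\frac{4J(4Jx+1)}{(4J-3)(4J+3+4x)},\qquad\text{so that}\qquad
 f_J(\tfrac12+y)-\tfrac12=\frac{15+(32J^2-16J+12)y}{2(4J-3)(4J+5+4y)}.
\]
For $0\leq y\leq1/J$ the last fraction is positive and at most
\[
 \frac{32J+5}{32J^2+16J-30}\leq\frac1{J-1}.
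\]
Thus $f_J$ maps $\mathcal I_J:=[\frac12,\frac12+\frac1J]$ into $\mathcal I_{J-1}$. Start from $x_n=\frac12$, iterate downwards, and let $n\to\infty$ along a diagonal subsequence. We obtain $x_J\in\mathcal I_J$, $J\geq1$, with $x_{J-1}=f_J(x_J)$ for all $J\geq2$. Given $B_0>0$, define
\[
 B_J:=\frac{(4J-1)B_{J-1}}{4J+3+4x_J},\qquad
 \beta_J:=\frac{4(1+x_J)B_J}{4J-1},\qquad
 \alpha_J:=\frac{4(4Jx_J+1)B_J}{(4J-3)(4J-1)}.
\]
Then $\beta_J=B_{J-1}-B_J$, and the first equation in \eqref{eq:system} holds. The second one is equivalent to $(J+1)\alpha_{J+1}=x_JB_J$, which is the relation $x_J=f_{J+1}(x_{J+1})$. Since
\[
 B_{J-1}/B_J=1+\tfrac3{2J}+\cO(J^{-2}),
\]
the numbers $B_J$ are comparable to $J^{-3/2}$. This gives the stated bounds on $\alpha_J$ and $\beta_J$.

By these bounds and \eqref{eq:orth}, $G_n$ converges in $L^1(ue^{-u}du)$ to a function $G$, and the right hand side of \eqref{eq:bdry} is $\cO(n^{-1/2})$ in $L^1_{\rm loc}(0,\infty)$. Hence $G_n\to G$ in $W^{1,1}_{\rm loc}(0,\infty)$, in particular pointwise, and $\mathcal DG=0$. So $G(u)=\gamma u^{-1/2}$ for a constant $\gamma$. Integrating term by term and using \eqref{eq:orth}, we find
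\[
 \gamma\,\frac{\sqrt\pi}2=\int_0^\infty G(u)\,ue^{-u}du=\sum_{J\geq1}J\alpha_J>0.
\]
We can therefore choose $B_0$ so that $\gamma=8^{-1/2}$. This proves \eqref{eq:dec} and \eqref{eq:sumrule}.
\end{proof}

\section{Sharp coercivity of the many-body Hamiltonian}
\label{s:coer}

We now turn Theorem~\ref{t:1} into an operator inequality. On the torus only discs smaller than the torus have (nearly) integer charges, so the large discs are estimated separately.

\subsection{Local charges}
For $z\in\mathbb R^2$ put $\psi_{j,z}:=\cZ W_z\varphi_j\in\mathfrak h$. Let $n_{j\sigma}(z)$ be the second quantisation of $|\psi_{j,z}\rangle\langle\psi_{j,z}|$ acting on spin $\sigma$, and define
\[
 d_j(z):=n_{j\up}(z)+n_{j\dn}(z)-\|\psi_{j,z}\|^2,\qquad Q_J(z):=\sum_{j<J}d_j(z).
\]
By \eqref{eq:Zak} and \eqref{eq:W},
\begin{equation}
\label{eq:dj}
 |\psi_{j,z}\rangle\langle\psi_{j,z}|=\frac1M\sum_{q\in\Lambda^*}e^{iq\wedge z}F_j(q)T_q,\qquad
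 d_j(z)=\frac1M\sum_{q\in\Lambda^*}e^{iq\wedge z}F_j(q)\tilde\rho_q.
\end{equation}
We integrate over $\mathbb R^2/\Lambda$ with the measure $d\mu=dz/2\pi$, of total mass $M$. Then \eqref{eq:dj} gives
\begin{gather}
\label{eq:lin}
 \int Q_J\,d\mu=JQ,\qquad\int\big(\|\psi_{j,z}\|^2-n_{j\up}+n_{j\dn}\big)\,d\mu=K,\\
\label{eq:quad}
 \int Q_JQ_{J'}\,d\mu=\frac{JJ'Q^2}M+\frac1M\sum_{q\neq0}e^{-u}P_J(u)P_{J'}(u)\,\tilde\rho_q^*\tilde\rho_q.
\end{gather}
Also, $\|d_j(z)\|=\|\psi_{j,z}\|^2=\sum_{p\in\Lambda}\epsilon_pe^{ip\wedge z}F_j(p)$. By Parseval's formula,
\begin{equation}
\label{eq:crude}
 \frac1M\sum_{q\in\Lambda^*}F_j(q)^2\tilde\rho_q^*\tilde\rho_q=\int d_j^2\,d\mu\leq M\sum_{p\in\Lambda}F_j(p)^2.
\end{equation}

\begin{lem}
\label{l:int}
For large $M$ and $1\leq J\leq M/10$, the following inequalities hold on the states with $N=M+Q$, up to errors of norm $\cO(e^{-M/2})$:
\begin{equation}
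\label{eq:int}
 \int Q_J^2\,d\mu\geq J|Q|,\qquad\int Q_JQ_{J+1}\,d\mu\geq0,\qquad\int Q_JQ_{J+1}\,d\mu\geq J|Q|-K.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:Zak} and \eqref{eq:Fj}, for $j,k\leq M/10$ and all $z$,
\[
 |\langle\psi_{j,z},\psi_{k,z}\rangle-\delta_{jk}|\leq5^{M/10}\sum_{p\in\Lambda\setminus0}e^{-|p|^2/8}\leq Ce^{-3M/5}.
\]
Orthonormalise these vectors with the inverse square root of their Gram matrix. This changes the integrals in \eqref{eq:lin} and \eqref{eq:int} by $\cO(M^Ce^{-3M/5})$ in norm. We may thus argue as if $\psi_{0,z},\dots,\psi_{J,z}$ were orthonormal.

For fixed $z$ the operators $n_{j\sigma}(z)$ are then commuting projections. In a joint eigenspace, $Q_J$ is an integer $m$ and $Q_{J+1}=m+d_J$, where $d_J\in\{-1,0,1\}$ and $|d_J|\leq1-n_{J\up}+n_{J\dn}$. For such numbers and either sign,
\[
 m^2\geq\pm m,\qquad m(m+d_J)\geq0,\qquad m(m+d_J)\geq\pm m-|d_J|.
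\]
We take the sign of $Q$, integrate in $z$, and apply \eqref{eq:lin}.
\end{proof}

\subsection{The coercive estimate}
In view of \eqref{eq:Ee}, the following theorem is equivalent to \eqref{eq:main}.

\begin{thm}
\label{t:2}
There are absolute constants $c,C>0$ such that, for all $M$, $|Q|\leq M$ and $0\leq g\leq1$,
\begin{equation}
\label{eq:coer}
 \cH+\tfrac12gK\ \geq\ |Q|\Big(\tfrac14\Delta_0+cg^{1/3}-C\sqrt{|Q|/M}\Big)
\end{equation}
on the space of states with $N=M+Q$.
\end{thm}

\begin{proof}
The left hand side is nonnegative. After enlarging $C$ we may therefore assume that $Q\neq0$ and that $\delta:=|Q|/M$ is small. In particular $M$ is large. Put
\[
 J_0:=\lfloor1/(10\delta)\rfloor\leq M/10.
\]
For $J>J_0$ we use $P_J^2\geq0$ and $P_JP_{J+1}\geq-\frac14(P_{J+1}-P_J)^2=-\frac14L_J^2$. Theorem~\ref{t:1} then gives, for $q\neq0$,
\[
 \tfrac12w(q)\geq e^{-u}\sum_{J\leq J_0}\big(\alpha_JP_J^2+\beta_JP_JP_{J+1}\big)-\tfrac14\sum_{J>J_0}\beta_JF_J(q)^2.
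\]
Multiply this by the nonnegative operator $M^{-1}\tilde\rho_q^*\tilde\rho_q$ and sum over $q\neq0$. The terms with $J\leq J_0$ are given by \eqref{eq:quad}. The other terms are bounded by \eqref{eq:crude}, together with \eqref{eq:sample} on dyadic ranges of $J$. Since $\alpha_J,\beta_J\leq CJ^{-5/2}$, we obtain
\begin{equation}
\label{eq:step}
 \cH\geq\sum_{J\leq J_0}\int\big(\alpha_JQ_J^2+\beta_JQ_JQ_{J+1}\big)\,d\mu-C\,\frac{Q^2J_0^{1/2}}M-C\,\frac M{J_0^{3/2}}.
\end{equation}
Both error terms are $\cO(|Q|\delta^{1/2})$.

For $g>0$ let $J_1$ be the least positive integer with $\sum_{J\geq J_1}\beta_J\leq g/2$. Then $J_1\leq Cg^{-2/3}$, and hence
\begin{equation}
\label{eq:J1}
 \sum_{J\geq J_1}J\beta_J\geq cg^{1/3}.
\end{equation}
For $g=0$ put $J_1=\infty$. In \eqref{eq:step} we apply the first inequality of \eqref{eq:int} to the squares. To the products we apply the second one if $J<J_1$, and the third one if $J\geq J_1$. The terms containing $K$ add up to at least $-\frac12gK$. The exponentially small errors are $\cO(M^{-1/2})=\cO(|Q|\delta^{1/2})$. Thus
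\[
 \cH+\tfrac12gK\geq|Q|\Big(\sum_{J\leq J_0}J\alpha_J+\sum_{J_1\leq J\leq J_0}J\beta_J-C\delta^{1/2}\Big).
\]
Dropping the restriction $J\leq J_0$ changes the two sums by $\cO(J_0^{-1/2})=\cO(\delta^{1/2})$. Now \eqref{eq:coer} follows from \eqref{eq:sumrule} and \eqref{eq:J1}.
\end{proof}

\section{Skyrmions and the value of the gap}
\label{s:sky}

It remains to find matching upper bounds. We first construct one skyrmion in the plane and then place many copies of it on the torus.

\subsection{Hartree--Fock trial states}
Let $\Pi_\up$ be the one-particle projection onto spin up, and let $\sigma_3=2\Pi_\up-I$. For $0\leq\Gamma\leq I$ on $\mathfrak h\otimes\mathbb C^2$, consider the gauge invariant quasi-free state with one-particle density matrix $\Gamma$. Wick's rule gives
\[
 \langle\rho_q^*\rho_q\rangle=|\tr T_q\Gamma|^2+\tr\big(T_q^*(I-\Gamma)T_q\Gamma\big).
\]
As in \cite{SBL,SZ}, we rewrite the exchange term as the square of a commutator. This yields
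\begin{equation}
\label{eq:Wick}
 \langle\cH\rangle=\cE_M(\Gamma-\Pi_\up)+\tfrac12\Delta_M\tr\Gamma(I-\Gamma),\qquad
 \langle K\rangle=-\tr\sigma_3(\Gamma-\Pi_\up),
\end{equation}
where $\cE_M$ is the nonnegative quadratic form
\begin{equation}
\label{eq:EM}
 \cE_M(A):=\frac1{2M}\sum_{q\neq0}w(q)\Big(|\tr T_qA|^2+\tfrac12\|[T_q,A]\|_2^2\Big).
\end{equation}
Its counterpart for operators on $L^2(\mathbb R)\otimes\mathbb C^2$ is
\begin{equation}
\label{eq:Eplane}
 \cE(A):=\frac1{4\pi}\int_{\mathbb R^2}w(q)\Big(|\tr W_qA|^2+\tfrac12\|[W_q,A]\|_2^2\Big)dq.
\end{equation}

\begin{lem}
\label{l:sky}
Let $k\in\{1,2\}$ and let $\lambda\geq2$ be an integer. There is an operator $A$, with finitely many nonzero entries in the basis $\varphi_j\otimes|\sigma\rangle$, such that $\Pi_\up+A$ is an orthogonal projection, $\tr A=-k$, and
\[
 \cE(A)\leq\tfrac14k\Delta_0+C\lambda^{-1/2},\qquad
 -\tr\sigma_3A\leq\begin{cases}C\lambda\log\lambda,&k=1,\\ C\lambda,&k=2.\end{cases}
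\]
\end{lem}

\begin{proof}
Put $R:=\lambda^{k+1}$ and, for $j\geq0$, define $\theta_j\in[0,\pi/2)$ by
\[
 \tan\theta_j=\eta_jt_j,\qquad t_j^2:=\frac{\lambda^kj!}{(j+k)!},\qquad\eta_j:=\max(1-j/R,0).
\]
Let $\Gamma=\Pi_\up+A$ be the projection onto the span of the orthonormal vectors
\[
 \chi_j:=\cos\theta_j\,\varphi_{j+k}\otimes|{\up}\rangle+\sin\theta_j\,\varphi_j\otimes|{\dn}\rangle,\qquad j\geq0.
\]
Put $s_j:=\sin^2\theta_j$, with $s_j:=1$ for $j<0$. This sequence is nonincreasing and vanishes for $j\geq R$. The partial trace of $A$ over the spin is diagonal, with entries $s_j-s_{j-k}$. Hence $\tr A=-k$. Also $-\tr\sigma_3A=k+2\sum_{j\geq0}s_j$, and $s_j\leq\min(1,t_j^2)$ gives the stated bounds on this quantity.

To estimate the first term in \eqref{eq:Eplane}, we note that $s_j-s_{j+1}\leq C/\lambda$ for all $j$. Indeed, for $j\leq\lambda$ the increments of $\cot^2\theta_j$ are $\cO(1/\lambda)$, as is $\cot^2\theta_0$. For $j\geq\lambda$ the increments of $\tan\theta_j$ are $\cO(1/\lambda)$. By \eqref{eq:Plan},
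\[
 |\tr W_qA|\leq k,\qquad\int|\tr W_qA|^2dq=2\pi\sum_{j\geq0}(s_j-s_{j-k})^2\leq C/\lambda.
\]
We use the first bound for $|q|\leq\lambda^{-1/2}$ and the second one elsewhere. The first term in \eqref{eq:Eplane} is then at most $C\lambda^{-1/2}$.

For the second term, Duhamel's formula gives $\|[W_q,A]\|_2\leq\|[q_1x-iq_2\partial_x,A]\|_2$. The square of the right hand side has angular average $2u\|[a,A]\|_2^2$. Since $(4\pi)^{-1}\int w(q)u\,dq=\frac14\Delta_0$, the second term is at most $\frac14\Delta_0\|[a,A]\|_2^2$. Now
\[
 \|[a,A]\|_2^2=\|(I-\Gamma)a^*\Gamma\|_2^2+\|(I-\Gamma)a\Gamma\|_2^2=\sum_{j\geq0}v_j^2+\Big(k\cos^2\theta_0+\sum_{j\geq0}\tilde v_j^2\Big),
\]
where $v_j$ and $\tilde v_j$ are the components of $a^*\chi_j$ and $a\chi_{j+1}$ orthogonal to the range of $\Gamma$:
\[
\begin{split}
 v_j&=\sqrt{j+1}\,\sin\theta_j\cos\theta_{j+1}-\sqrt{j+k+1}\,\cos\theta_j\sin\theta_{j+1},\\
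 \tilde v_j&=\sqrt{j+1}\,\cos\theta_j\sin\theta_{j+1}-\sqrt{j+k+1}\,\sin\theta_j\cos\theta_{j+1}.
\end{split}
\]
We have $\tilde v_j^2-v_j^2=k(s_j-s_{j+1})$, and therefore $\|[a,A]\|_2^2=k+2\sum v_j^2$. Finally,
\[
 \sqrt{j+k+1}\,t_{j+1}=\sqrt{j+1}\,t_j\leq\lambda^{k/2}.
\]
So $|v_j|\leq\lambda^{k/2}(\eta_j-\eta_{j+1})$ and $\sum v_j^2\leq\lambda^k/R=1/\lambda$.
\end{proof}

The next lemma superposes copies of a trial state. Placing them at random takes care of the long range of the interaction.

\begin{lem}
\label{l:many}
Let $\Pi_\up+A$ be an orthogonal projection on $\mathfrak h\otimes\mathbb C^2$, where $A$ has rank at most $r$ and $\tr A=-k<0$. If $n\geq1$ and $nk\leq M$, then
\[
 e(-nk)\leq n\Big(\cE_M(A)-\tfrac12g\tr\sigma_3A+C_r(n/M)^{1/3}\Big).
\]
\end{lem}

\begin{proof}
In this proof constants depend on $r$. Note that $\|A\|\leq1$ and $\cE_M(A)\leq C$. Put $\tau:=n/M$. Let $\xi_1,\dots,\xi_n$ be independent and uniformly distributed in $\Lambda^*/\Lambda$, and put
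\[
 A_i:=T_{\xi_i}AT_{\xi_i}^*,\qquad X:=\Pi_\up+\sum_iA_i,\qquad\Gamma:=\sin^2(\pi X/2).
\]
Then $0\leq\Gamma\leq I$. Each $\Pi_\up+A_i$ is a projection, so
\[
 Y:=X^2-X=\sum_{i\neq j}A_iA_j.
\]
By \eqref{eq:twirl}, $\bar A:=\mathbb EA_i$ and $\mathbb EA_i^2$ have norm $\cO(1/M)$. We expand $\mathbb E\tr Y^2$. A term with two distinct indices is bounded by $\mathbb E\tr(A_1^2A_2^2)=\cO(M^{-1})$. In the other terms, each $A_i$ occurring once can be replaced by $\bar A$. So terms with three and four distinct indices are $\cO(M^{-2})$ and $\cO(M^{-3})$ respectively. Hence $\mathbb E\|Y\|_2^2\leq Cn\tau$.

For real $x$, both $|\sin^2(\pi x/2)-x|$ and $|\sin\pi x|$ are at most $C|x^2-x|$. Since $Y$ has rank at most $nr$, it follows that
\begin{equation}
\label{eq:close}
 \mathbb E\|\Gamma-X\|_2^2+\mathbb E\tr\Gamma(I-\Gamma)\leq Cn\tau,\qquad\mathbb E\|\Gamma-X\|_1\leq Cn\tau^{1/2}.
\end{equation}

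Put $\kappa:=\tau^{1/3}$ and write $\cE_M=\cE'+\cE''$, where $\cE'$ consists of the terms $|\tr T_qA|^2$ in \eqref{eq:EM} with $0<|q|\leq\kappa$. For such $q$ the variable $\tr T_q(\Gamma-\Pi_\up)$ has mean zero, by \eqref{eq:twirl} and the invariance of the law of $\Gamma$ under conjugation by each $T_\xi$. By Duhamel's formula, changing one $\xi_i$ changes $\Gamma$ by at most $C$ in trace norm. The variable is thus a sum of $n$ bounded martingale differences, and its variance is at most $Cn$. As $M^{-1}\sum_{0<|q|\leq\kappa}w(q)\leq C\kappa$,
\[
 \mathbb E\,\cE'(\Gamma-\Pi_\up)\leq Cn\kappa.
\]
Since the $M^{-1/2}T_q$ form an orthonormal basis, we have $\cE''(B)\leq C\kappa^{-1}\|B\|_2^2$ for every $B$. By independence,
\[
 \mathbb E\,\cE''(X-\Pi_\up)\leq\mathbb E\,\cE_M(X-\Pi_\up)=n\cE_M(A)+n(n-1)\cE_M(\bar A).
\]
Here $\cE_M(\bar A)=\cO(e^{-M})$, because $\bar A$ acts only on the spin. The triangle inequality for $(\mathbb E\,\cE'')^{1/2}$ and \eqref{eq:close} now give
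\[
 \mathbb E\,\cE_M(\Gamma-\Pi_\up)\leq n\cE_M(A)+Cn\big(\kappa+(\tau/\kappa)^{1/2}\big)\leq n\cE_M(A)+Cn\tau^{1/3}.
\]

Consider the average over the $\xi_i$ of the quasi-free states defined by $\Gamma$. By \eqref{eq:Wick} and \eqref{eq:close}, the expectation of $\cH+\frac12gK$ in it obeys the bound in the lemma. For fixed $\xi_i$ the particle number has mean $\tr\Gamma$ and variance $\tr\Gamma(I-\Gamma)$. Since $\tr X=M-nk$, \eqref{eq:close} shows that the expectation of $|Q+nk|$ is at most $Cn\tau^{1/2}$. By Lemma~\ref{l:lip},
\[
 \cH+\tfrac12gK\geq e(-nk)-C|Q+nk|
\]
on the whole Fock space, and this completes the proof.
\end{proof}

\subsection{The charge gap}
For $Q\neq0$ define the energy per charge by
\[
 \varepsilon(M,Q,g):=|Q|^{-1}\big(E(M+Q)-E(M)+\tfrac12\Delta_0Q\big).
\]
In the next theorem $g$ is fixed, and limits are taken along arbitrary sequences with $Q\neq0$ and $|Q|/M\to0$. The choice $Q=\pm1$ in \eqref{eq:lim0} gives \eqref{eq:gap}.

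\begin{thm}
\label{t:3}
For $g=0$,
\begin{equation}
\label{eq:lim0}
 \lim\varepsilon(M,Q,0)=\tfrac14\sqrt{\pi/2},
\end{equation}
and $\langle K\rangle/|Q|\to\infty$ for any choice of ground states. For $0<g\leq1$ and even $Q$,
\begin{equation}
\label{eq:limg}
 cg^{1/3}\leq\liminf\big(\varepsilon-\tfrac14\Delta_0\big)\leq\limsup\big(\varepsilon-\tfrac14\Delta_0\big)\leq Cg^{1/3}.
\end{equation}
For arbitrary $Q$ the same holds with $C(g\log(2/g))^{1/3}$ on the right. If $g>0$ is small enough and $Q$ is even, then any choice of ground states satisfies
\begin{equation}
\label{eq:spin}
 cg^{-2/3}\leq\liminf\langle K\rangle/|Q|\leq\limsup\langle K\rangle/|Q|\leq Cg^{-2/3}.
\end{equation}
\end{thm}

\begin{proof}
Along our sequences $M\to\infty$. By \eqref{eq:Ee} we can replace $\varepsilon$ by $e(Q)/|Q|$, and the lower bounds on it then follow from Theorem~\ref{t:2}.

For the upper bounds fix $k$ and $\lambda$, and take $A$ from Lemma~\ref{l:sky}. It involves finitely many $\varphi_j$. For those, \eqref{eq:Zak} and \eqref{eq:Fj} give
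\begin{equation}
\label{eq:transfer}
 \langle\cZ\varphi_j,T_q\cZ\varphi_{j'}\rangle-\langle\varphi_j,W_q\varphi_{j'}\rangle\longrightarrow0,\qquad M\to\infty,
\end{equation}
uniformly in $q\in\Lambda^*$ with $|q|\leq b/2$. Let $A_M$ be the operator on $\mathfrak h\otimes\mathbb C^2$ which has the same matrix as $A$ with respect to the orthonormalised vectors $\cZ\varphi_j$. Then $\Pi_\up+A_M$ is a projection, and the rank, $\tr A$ and $\tr\sigma_3A$ are unchanged. For $A_M$, the bracket in \eqref{eq:EM} is a fixed polynomial in finitely many matrix elements of $T_q$ and their conjugates. It is uniformly bounded, so \eqref{eq:transfer} and convergence of Riemann sums give $\cE_M(A_M)\to\cE(A)$. Lemmas~\ref{l:lip}, \ref{l:sky} and \ref{l:many} now show that, for $Q$ divisible by $k$,
\[
 \limsup\frac{e(Q)}{|Q|}\leq\tfrac14\Delta_0+C\lambda^{-1/2}+Cg\lambda(\log\lambda)^{2-k}.
\]
If $g=0$ we take $k=1$ and let $\lambda\to\infty$, which proves \eqref{eq:lim0}. If $g>0$ we take $k=2$ with $\lambda$ comparable to $g^{-2/3}$, or $k=1$ with $\lambda$ comparable to $(g\log(2/g))^{-2/3}$. This proves the two remaining upper bounds.

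To estimate $\langle K\rangle$, we use a ground state for $g$ as a trial state for another value $g'\in[0,1]$:
\[
 e(Q,g')\leq e(Q,g)+\tfrac12(g'-g)\langle K\rangle.
\]
The left hand side is bounded from below by Theorem~\ref{t:2}. For $g=0$ we get $\liminf\langle K\rangle/|Q|\geq c(g')^{-2/3}$ for every $g'\in(0,1]$, so the ratio diverges. For $g>0$ we use \eqref{eq:limg}. The choice $g'=0$ gives the upper bound in \eqref{eq:spin}, and the choice $g'=C_1g$, with a large absolute constant $C_1$, gives the lower bound.
\end{proof}

\noindent
{\bf Remark.}
For $Q=\pm1$ and $g>0$, the prediction of \cite{SKKR} for the correction to $\frac14\Delta_0$ has the order $(g|\log g|)^{1/3}$ of our upper bound. We do not prove that the logarithm is necessary there. By \eqref{eq:limg} it is absent for even $Q$, and by Lemma~\ref{l:lip} it is then also absent whenever $|Q|\to\infty$. We also note that the lower bound uses the number of spin components, through the condition $|Q_{J+1}-Q_J|\leq1$ in Lemma~\ref{l:int}. It does not cover Landau levels with more than two components, such as that of graphene.

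\end{document}
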